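\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\HM}{H_{\mathcal{M}}}
\newcommand{\HZ}{H_{\mathcal{M}, \mathbb{Z}}}
\newcommand{\HD}{H_{\mathcal{D}}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
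\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}

\begin{document}
\title[Integral Classes for Symmetric Powers]{Integral Motivic Classes for Symmetric Powers of Elliptic Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an elliptic curve $E/\Qb$ without complex multiplication and $m$ divisible by $4$, Beilinson's conjecture predicts an integral motivic class with non-zero regulator that accounts for the zero of $L(\Sym^m E, s)$ at $s = m/2$. We construct such a class for $m = 4, 8, 12$ and infinitely many $E$, including all those with $1/j(E) \in \Zb$. Its regulator is a value of a higher Green's function. For every even $m$, we also obtain arbitrarily many independent integral classes for suitable curves over number fields.
\end{abstract}
\maketitle

\section{Introduction}
Let $E$ be an elliptic curve over a number field $F$, and $m = 2k$ a positive even integer. The group $\{\pm 1\}^m \rtimes S_m$ acts on $E^m$. It has a character $\varepsilon$, which is the product map on $\{\pm 1\}^m$ and the sign on $S_m$, and the associated projector $e$ cuts $\Sym^m H^1(E)$ out of the cohomology of $E^m$ \cite{Scholl90}. The motivic cohomology group attached to the near-central point $s = k$ of $L(\Sym^m E, s)$ is
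$$
\HM(E) := e\, \CH^{k+1}(E^m, 1),
$$
where all Chow groups have rational coefficients. It contains the subspace $\HZ(E)$ of \textit{integral classes}. These are the classes that come from $K_1$ of a regular, proper model over the ring of integers, after a finite extension of $F$ \cite{Scholl00}.

Each embedding $\sigma: F \to \Cb$ gives a regulator $r_\sigma: \HM(E) \to \Rb$ (see \eqref{eq:rsigma}), and together they define a map
\begin{equation}
\label{eq:reg}
r: \HZ(E) \otimes \Rb \to \HD(E) := \{ (x_\sigma) \in \Rb^{\mathrm{Hom}(F, \Cb)} : x_{\bar\sigma} = (-1)^k x_\sigma \}.
\end{equation}
If $E$ has no complex multiplication (CM), Beilinson's conjecture \cite{Beilinson85} asserts that $r$ is an isomorphism, and relates its determinant to the leading coefficient of the $L$-function at $s = k$. The existence part of the conjecture is the surjectivity of $r$. For example, if $F = \Qb$ and $4 \mid m$, then $L(\Sym^m E, s)$ is automorphic \cite{NT21} and has a simple zero at $s = k$, and one asks for a single integral class with non-zero regulator. To our knowledge, for $m \ge 4$ there has been no curve without CM, over any number field, for which the map \eqref{eq:reg} was known to be non-zero.

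For a discriminant $d < 0$, let $H_d(X) \in \Zb[X]$ be the Hilbert class polynomial, whose roots are the singular moduli of discriminant $d$. For $t \in \Cb$, let $z_t$ be a point of the upper half-plane $\Hb$ with $j(z_t) = t$. Our main result is the following.

\begin{thm}
\label{thm:main}
Let $m = 2k \in \{4, 8, 12\}$, and let $E$ be an elliptic curve over a number field $F$. Suppose that $H_d(j(E))$ is the inverse of a non-zero algebraic integer for some discriminant $d < 0$. Then $E$ has no CM, and there is an integral class $\xi \in \HZ(E)$ such that
\begin{equation}
\label{eq:main}
r_\sigma(\xi) = C \sum_{H_d(t) = 0} G_{k+1}(z_{\sigma(j(E))}, z_t) \neq 0
\end{equation}
for every embedding $\sigma: F \to \Cb$. Here $G_{k+1}$ is the higher Green's function for $\PSL_2(\Zb)$ (see \eqref{eq:G}), and $C \neq 0$ depends only on $m$ and $d$.
\end{thm}

Taking $d$ of class number one, we obtain the existence part of Beilinson's conjecture for thirteen infinite families of curves over $\Qb$.

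\begin{cor}
\label{cor:Q}
Let $E/\Qb$ be an elliptic curve with $j(E) = j_0 + 1/n$, where $j_0$ is a rational singular modulus and $n$ is any non-zero integer. Then the regulator \eqref{eq:reg} is surjective for $m = 4, 8, 12$. In particular,
$$
\dim_\Qb \HZ(E) \ge \mathrm{ord}_{s = k} L(\Sym^m E, s).
$$
\end{cor}

\begin{rmk}
The case $j_0 = 0$ contains the curves $y^2 + xy = x^3 + b$ for all non-zero integers $b$, as well as the curve $X_1(15)$, whose $j$-invariant is $-1/15$.
\end{rmk}

Over $\Qb$, the target of \eqref{eq:reg} vanishes when $m \equiv 2 \bmod 4$. The three exponents above are therefore enough to treat $K_1$ of the first fifteen powers of $E$, in every codimension.

\begin{cor}
\label{cor:powers}
Let $E$ be as in Corollary \ref{cor:Q}, and $X = E^g$ with $g \le 15$. For every $q \ge 0$, the real Deligne cohomology $\HD^{2q+1}(X_{/\Rb}, \Rb(q+1))$ is spanned by the regulators of integral classes in $\CH^{q+1}(X, 1)$ and the classes of algebraic cycles of codimension $q$ on $X$.
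\end{cor}

The hypothesis of Theorem \ref{thm:main} comes from an exact criterion for the integrality of our classes, which is given by Propositions \ref{prop:criterion} and \ref{prop:residue}. For $m = 4$, a cancellation at the prime $2$ gives a larger family. It contains the curve $X_1(11)$, whose $j$-invariant is $-2^{12}/11$.

\begin{thm}
\label{thm:two}
Let $E/\Qb$ be an elliptic curve with $j(E) = 2^{12}/n$ for a non-zero integer $n$. Then the regulator \eqref{eq:reg} is surjective for $m = 4$.
\end{thm}

By letting the field vary, we can reach regulators of higher rank, and all even exponents.

\begin{thm}
\label{thm:rank}
Let $n$ be a positive integer.
\begin{enumerate}
\item If $m \in \{4, 8, 12\}$ and $n \le 13$, there are infinitely many elliptic curves without CM, over totally real fields of degree $n$, for which \eqref{eq:reg} maps onto $\HD(E) = \Rb^n$.
\item For any even $m \ge 2$, there are infinitely many elliptic curves without CM, over number fields, for which \eqref{eq:reg} has rank at least $n$.
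\end{enumerate}
In both cases, the curves have distinct $j$-invariants.
\end{thm}

\begin{rmk}
We prove nothing about the injectivity of $r$, nor about the predicted relation between \eqref{eq:main} and the $L$-function. For $m > 8$, the results above use a theorem from the recent preprint \cite{Du26} of Du, which is recalled as Theorem \ref{thm:Du}. For $m \le 8$, they are independent of it.
\end{rmk}

For a product of two elliptic curves over $\Qb$, one can import cycles from a product of modular curves. This was done by Beilinson \cite{Beilinson85}, and the integrality of his classes was studied by Scholl \cite{Scholl00}. Flach \cite{Flach92} and Mildenhall \cite{Mildenhall92} obtained non-integral classes on $E^2$ in a similar way. No analogue of this construction is known on $E^m$ for the higher symmetric powers. The Eisenstein symbol does give classes for all $m$, but these belong to the point $s = m+1$ (see \cite{MS91}).

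The relation between higher Green's functions and cycles on powers of elliptic curves goes back to Gross-Zagier \cite{GZ86} and Zhang \cite{Zhang97}. Mellit \cite{Mellit08} showed that these functions are the regulators of families of higher Chow cycles, provided that suitable families exist, and he constructed one for $m = 2$. This point of view was developed further by Sreekantan \cite{Sreekantan22}, Doran-Kerr \cite{DK25} and Brown-Fonseca \cite{BF25}. These works are directed at the fibers with CM, and at the algebraicity conjecture of Gross and Zagier. Our concern is with the fibers without CM, and with the behavior of the cycles at the finite places.

The proof of Theorem \ref{thm:main} runs as follows. For small $m$, a CM cycle on the $m$-th power of the universal elliptic curve is rationally equivalent to zero. A rational equivalence restricts to a class $\xi \in \HM(E)$ on every other fiber. At each place of $F$, the size of $\xi$ measures how close $E$ is to the CM curves. At a finite place, the measure is a weighted sum of intersection multiplicities on the modular curve, and the hypothesis on $j(E)$ makes all of them zero. At an infinite place, it is a Poincar\'e series whose terms all have the same sign, so it cannot vanish. This use of the sign of $G_{k+1}$ is due to Li \cite{Li21}, who deduced from it that differences of singular moduli are never units. We also use his theorem to see that the curves in Theorem \ref{thm:main} have no CM.

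Two further points are essential. First, we do not write the cycles down, and only compute their boundaries in $\ell$-adic cohomology. This is enough because of the results of Spiess \cite{Spiess99} and Kahn \cite{Kahn03} on cycles over finite fields. Second, the primes of multiplicative reduction impose no condition. The denominator of $j(E)$ is therefore free, which is why there are infinitely many examples over $\Qb$.

\section{CM Cycles and Higher Chow Cycles}
\label{sec:cycles}
We view all number fields inside $\Qbar \subset \Cb$, and take $\sqrt{d} \in \Hb$ for $d < 0$. For $N \ge 3$, let $Y(N)$ be the moduli scheme over $\Zb[1/N]$ of elliptic curves with a basis of their $N$-torsion, and $W_N \to Y(N)$ the $m$-th fiber power of the universal curve. The group $\GL_2(\Zb/N\Zb)$ acts on both, and commutes with $e$.

In characteristic zero, the map $W_{N'} \to W_N$ is a finite \'etale Galois cover when $N \mid N'$. The $\GL_2(\Zb/N\Zb)$-invariant part of $\CH^a(W_N, b)$ is therefore independent of $N$, and we denote it by $\CH^a(W, b)$. For $b = 0$, this is the Chow group of the $m$-th power $W$ of the universal curve over the stack $\mathcal{M}_{1,1}$. If $S$ is a finite subset of the $j$-line, we use the same convention for the reduced preimage $W_S$ of $S$ and for its complement $W \setminus W_S$.

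Let $t$ be a singular modulus of discriminant $d = d(t)$, and $y \in Y(N)(\Qbar)$ a point above $t$. The curve $E_y$ has a unique endomorphism that acts on its Lie algebra by $\sqrt{d}$. Let $\Gamma_y \subset E_y^2$ be its graph, and set
$$
Z_y := e\, [\Gamma_y^k] \in e\, \CH^k(E_y^m).
$$
Changing the sign of $\sqrt{d}$ multiplies $Z_y$ by $(-1)^k$. By a \textit{CM divisor}, we mean a finite formal sum $D = \sum_t c(t) [t]$ of singular moduli with $c(t) \in \Qb$. If $S$ is its support, we obtain a class
$$
Z(D) := \sum_{j(y) \in S} c(j(y)) Z_y \in e\, \CH^k(W_{S, \Qbar}).
$$
We say that $D$ is \textit{defined over} $F$ if
\begin{equation}
\label{eq:defined}
c(\tau t) = \big( \tau \sqrt{d(t)} / \sqrt{d(t)} \big)^k c(t)
\end{equation}
for all $t$ and all $\tau \in \Gal(\Qbar/F)$. In that case $Z(D)$ is Galois invariant. For example, the divisor
$$
D_d := \sum_{H_d(t) = 0} [t]
$$
is defined over $\Qb$ when $k$ is even. We call $D$ \textit{principal} if the image of $Z(D)$ in $\CH^{k+1}(W_{\Qbar})$ is zero. This notion depends on $m$. The next lemma is known (see \cite{Du26}, and \cite{BF25} for the use of $\mathcal{M}_{1,3}$), and we include its short proof.

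\begin{lemma}
\label{lemma:small}
If $m \le 8$, then every CM divisor is principal.
\end{lemma}

\begin{proof}
The complement in $W$ of the divisors $x_a = 0$ and $x_a = x_b$ is the moduli stack $\mathcal{M}_{1, m+1}$ of pointed curves of genus one. By a theorem of Belorousski \cite{Belorousski98}, the rational Chow ring of $\mathcal{M}_{1, n}$ is $\Qb$ for $n \le 10$. So $\CH^{k+1}(W_{\Qbar})$ is spanned by cycles supported on these divisors. Each divisor is fixed pointwise by a sign change or a transposition, on which $\varepsilon$ takes the value $-1$. Hence $e\, \CH^{k+1}(W_{\Qbar}) = 0$.
\end{proof}

For larger $m$, we need the modularity of Heegner cycles in the Chow group. Put $\Delta = 1$ if $k$ is even, and $\Delta = -3$ if $k$ is odd. Let $d < 0$ be the product of $\Delta$ and a discriminant. The Heegner cycle $\mathcal{Z}_\Delta(d) \in \CH^{k+1}(W_{\Qbar}) \otimes \Cb$ is the sum of the suitably normalized cycles $Z_y$ over the classes of integral binary quadratic forms of discriminant $d$, weighted by the genus character $\chi_\Delta$ and the inverse orders of the stabilizers (see section 1.1 of \cite{Du26}). Only two features of the definition matter here.
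\begin{itemize}
\item If $k$ is even, then $\mathcal{Z}_1(d)$ is a linear combination of the images of the classes $Z(D_{d/f^2})$, in which $Z(D_d)$ has non-zero coefficient.
\item If $d$ is fundamental, then $\mathcal{Z}_\Delta(d)$ is a non-zero multiple of the image of $Z(D'_d)$, for a divisor of the form $D'_d = \sum_{H_d(t) = 0} \pm [t]$.
\end{itemize}
The following is the level one case of Du's theorem, restricted to the open Kuga-Sato variety.

\begin{thm}[Theorem 1.2 in \cite{Du26}]
\label{thm:Du}
The cycles $\mathcal{Z}_\Delta(d)$ are the Fourier coefficients of an element of $\mathcal{S} \otimes \CH^{k+1}(W_{\Qbar})$, where $\mathcal{S}$ is a finite dimensional space of vector-valued cusp forms of weight $k + 3/2$. For $k$ even, $\mathcal{S}$ corresponds to the space of Jacobi cusp forms of weight $k+2$ and index $1$.
\end{thm}

\begin{prop}
\label{prop:principal}
If $m \in \{4, 8, 12\}$, then $D_d$ is principal for every discriminant $d < 0$. For any even $m$, there are infinitely many non-zero principal CM divisors whose supports are pairwise disjoint and stable under $\Gal(\Qbar/\Qb)$.
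\end{prop}

\begin{proof}
The cases $m = 4, 8$ are contained in Lemma \ref{lemma:small}. There is no non-zero Jacobi cusp form of weight $8$ and index $1$ \cite{EZ85}. So for $m = 12$, all the cycles $\mathcal{Z}_1(d)$ vanish, and the first claim follows by induction on the conductor of $d$.

For the second claim, split the fundamental discriminants $d < 0$ divisible by $\Delta$ into disjoint sets of size $1 + \dim \mathcal{S}$. For each set, the images of the classes $Z(D'_d)$ are linearly dependent over $\Cb$, hence over $\Qb$. A non-trivial relation gives the required divisor.
\end{proof}

Now let $D$ be a principal CM divisor defined over $F$, with support $S$. Rational higher Chow groups satisfy Galois descent, so $Z(D)$ lies in the kernel of the second map in Bloch's localization sequence over $F$,
$$
e\, \CH^{k+1}(W \setminus W_S, 1) \xrightarrow{\ \partial\ } e\, \CH^k(W_S) \longrightarrow e\, \CH^{k+1}(W).
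$$
We fix a class $\Xi_D$ with
\begin{equation}
\label{eq:Xi}
\partial\, \Xi_D = Z(D).
\end{equation}
Let $E/F$ be an elliptic curve with $j(E) \notin S$. A basis of $E[N]$ gives a point $x$ of $Y(N)$ over $F' = F(E[N])$, and the fiber of $W_N$ at $x$ is $E_{F'}^m$. Since $\Xi_D$ is invariant under $\GL_2(\Zb/N\Zb)$, its restriction to this fiber does not depend on the basis or on $N$. It is therefore invariant under $\Gal(F'/F)$, and descends to a class
$$
\xi_D(E) \in \HM(E).
$$
This construction commutes with extensions of $F$. The results of the next section hold for any choice of $\Xi_D$.

\section{Regulators at the Infinite and Finite Places}
Throughout this section, $D = \sum c(t)[t]$ is a principal CM divisor defined over $F$ with support $S$, and $j(E) \notin S$. Let $U \subset Y(N)_F$ be the complement of the points above $S$. We write $\Vc$ for the local system on $Y(N)$ with fibers $\Sym^m H^1(E_y)(k)$, in either the Betti or the $\ell$-adic realization. It has weight zero. The cycle class of $Z_y$ is denoted by $\lambda_y \in \Vc_y$.

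\subsection{Infinite Places}
The higher Green's function is defined by the convergent series
\begin{equation}
\label{eq:G}
\begin{split}
G_{k+1}(z, z') &:= -2 \sum_{\gamma \in \PSL_2(\Zb)} Q_k(\cosh \mathrm{dist}(z, \gamma z')), \\
Q_k(w) &:= \int_0^\infty \big(w + \sqrt{w^2 - 1} \cosh u\big)^{-k-1} du,
\end{split}
\end{equation}
for inequivalent points $z, z' \in \Hb$, where $\mathrm{dist}$ is the hyperbolic distance. Since the integrand is positive, we have
\begin{equation}
\label{eq:negative}
G_{k+1}(z, z') < 0.
\end{equation}
As a function of $z$, it is invariant under $\PSL_2(\Zb)$, tends to zero at the cusp, and satisfies
\begin{equation}
\label{eq:laplace}
4 \Im(z)^2 \partial_z \partial_{\bar z}\, g = k(k+1)\, g.
\end{equation}
Near $z'$, it is equal to $2 u \log |z - z'| + O(1)$, where $u$ is the order of the stabilizer of $z'$ in $\PSL_2(\Zb)$ (see section II.2 of \cite{GZ86}). We write $u(t)$ for this order when $z' = z_t$.

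We next normalize the regulator. Let $V_\Rb$ be the space of real polynomials in $X$ of degree at most $m$, with its usual action of $\SL_2(\Rb)$ and a non-zero invariant symmetric form $\langle\ ,\ \rangle$, which we extend bilinearly to $V_\Cb$. For the family $E_z = \Cb/(\Zb + \Zb z)$ over $\Hb$, the local system $\Vc \otimes \Rb$ is constant with fiber $V_\Rb$. Its Hodge filtration at $z$ is
$$
\Fil^a = \{ P \in V_\Cb : (X - z)^{k + a} \text{ divides } P \},
$$
and $\Fil^0$ is orthogonal to $\Fil^1$. The real vectors of type $(0, 0)$ are spanned by
$$
\eta_z := \Im(z)^{-k} (X - z)^k (X - \bar z)^k.
$$
The map $z \mapsto \eta_z$ is $\SL_2(\Rb)$-equivariant, and $\langle \eta_z, \eta_z \rangle$ is a non-zero constant. If $E \otimes_\sigma \Cb \cong E_z$, we define $r_\sigma$ to be Beilinson's regulator followed by the isomorphism
\begin{equation}
\label{eq:rsigma}
e\, \HD^{m+1}(E_z^m, \Rb(k+1)) = V_\Cb / (\Fil^1 + i V_\Rb) \xrightarrow{\ \sim\ } \Rb, \quad \nu \mapsto \Re \langle \nu, \eta_z \rangle.
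\end{equation}
This identifies the $\varepsilon$-part of the real Deligne cohomology of $E^m$ with the space $\HD(E)$ in \eqref{eq:reg}.

For an embedding $\sigma: \Qbar \to \Cb$, set
\begin{equation}
\label{eq:GD}
G_D^\sigma(z) := \sum_{t \in S} \frac{c(t)}{u(t)} \bigg( \frac{\sigma(\sqrt{d(t)})}{i} \bigg)^k G_{k+1}(z, z_{\sigma(t)}).
\end{equation}
By \eqref{eq:defined}, this only depends on the restriction of $\sigma$ to $F$. The following formula is essentially due to Mellit \cite{Mellit08} (see also \cite{Zhang97, DK25}). We give a proof that uses nothing about $\Xi_D$ beyond \eqref{eq:Xi}.

\begin{prop}
\label{prop:arch}
There is a real constant $C_k \neq 0$, depending only on $k$, such that
$$
r_\sigma(\xi_D(E)) = C_k\, G_D^\sigma(z_{\sigma(j(E))}).
$$
\end{prop}

\begin{proof}
Extend scalars to $\Cb$ through $\sigma$. The cycle class of $\Xi_D$ in the theory of mixed Hodge modules \cite{Saito90} is an extension
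$$
0 \to \Vc(1) \to \Wc \to \Qb \to 0
$$
of admissible variations of mixed Hodge structure on $U(\Cb)$ (see e.g.\ \cite{KL07, DK25}). Its fibers are the regulators of the fibers of $\Xi_D$. By \eqref{eq:Xi}, the residue of its topological class at a point $y$ above $t \in S$ is $c(t) \lambda_y$, up to a universal sign.

We pull this back to $\Hb$. Locally, choose a flat real lift $w_\Rb$ and a holomorphic lift $w_F \in \Fil^0 \Wc$ of $1 \in \Qb$, and put $\nu := w_F - w_\Rb$. This is a holomorphic function with values in $V_\Cb$. The function
$$
g(z) := \Re \langle \nu(z), \eta_z \rangle
$$
is the regulator of the fiber of $\Xi_D$ at $z$. It is defined when $j(z) \notin \sigma(S)$, and is invariant under $\PSL_2(\Zb)$. We will show that it has the properties that characterize a multiple of $G_D^\sigma$.

\textit{The differential equation.} By Griffiths transversality, $\nu'(z)$ lies in $\Fil^{-1}(\Vc(1)) = \Fil^0$. On the other hand, $\partial_{\bar z} \eta_z$ is a scalar multiple of $(X - z)^{k+1} (X - \bar z)^{k-1} \in \Fil^1$. Therefore
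$$
\partial_z \partial_{\bar z} \langle \nu, \eta_z \rangle = \langle \nu', \partial_{\bar z} \eta_z \rangle + \langle \nu, \partial_z \partial_{\bar z} \eta_z \rangle = \langle \nu, \partial_z \partial_{\bar z} \eta_z \rangle.
$$
For real $X$, the function $\eta_z$ is the $(-k)$-th power of the Poisson kernel, and satisfies \eqref{eq:laplace}. So does $g$.

\textit{The singularities.} Let $z_0 \in \Hb$ correspond to a point $y$ above $t \in S$. By admissibility, we can choose $w_F$ to be a section of Deligne's canonical extension of $\Wc$ across $z_0$. Then $\nu(z)$ is the sum of $\pm c(t) \lambda_y \log(z - z_0)$ and a function holomorphic at $z_0$. As $\lambda_y$ and $\eta_z$ are real, we get
$$
g(z) = \pm c(t) \langle \lambda_y, \eta_{z_0} \rangle \log |z - z_0| + O(1).
$$
The component of the class of $\Gamma_y$ in $H^1 \otimes H^1$ corresponds to the endomorphism of $H^1(E_{z_0}, \Rb)$ that is $\sigma(\sqrt{d(t)})/i$ times the complex structure. The complex structure is a non-zero real tensor of type $(0, 0)$, and varies equivariantly with $z_0$. Hence $\lambda_y$ is equal to $(\sigma(\sqrt{d(t)})/i)^k \eta_{z_0}$, up to a non-zero factor depending only on $k$. So there is a constant $C_k \neq 0$ such that $g - C_k G_D^\sigma$ is bounded near every singularity.

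\textit{The cusp.} Let $\Nc$ be the logarithm of the unipotent monodromy of $\Wc$ at the cusp $\infty$, and $M_\bullet$ the relative monodromy filtration, which exists by admissibility. Choose a real lift $w \in M_0$ of $1$. Then $\Nc w$ lies in $M_{-2}(\Vc(1))$. On $\Vc(1)$, the operator $\Nc$ is a single Jordan block of size $2k+1$, and $M_\bullet$ is centered at $-2$. Its image there is $M_{2k-4}(\Vc(1))$, which contains $M_{-2}(\Vc(1))$ because $k \ge 1$. After changing $w$ by a real element of $\Vc(1)$, we thus have $\Nc w = 0$. Take $w_\Rb = w$, and take $w_F$ in the canonical extension. Then $\nu$ is a section of the canonical extension of $\Vc$, that is,
$$
\nu(z) = \sum_{a = 0}^{m} f_a(z) (X - z)^a
$$
with $f_a$ bounded as $\Im(z) \to \infty$. By equivariance,
$$
\langle (X - z)^a, \eta_z \rangle = \Im(z)^{a - k} \langle (X - i)^a, \eta_i \rangle,
$$
and this is zero for $a > k$. So $g$ is bounded near the cusp.

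It follows that $h := g - C_k G_D^\sigma$ is a bounded solution of \eqref{eq:laplace} outside a discrete set, and so extends to a smooth solution on $\Hb$. Its mean value on the hyperbolic circle of radius $\rho$ about $z$ is $P_k(\cosh \rho) h(z)$, where $P_k$ is the Legendre polynomial. Letting $\rho \to \infty$ gives $h = 0$.
\end{proof}

\subsection{A Criterion for Integrality}
We use the following facts from section 1 of \cite{Scholl00}. Integral classes are preserved by correspondences. A class is integral if and only if it becomes so over a finite extension of $F$. If a regular, proper, flat model over $\Oc_F$ exists, the integral classes are those that come from its $K$-theory.

In studying integrality, we may therefore assume that $E[12] \subset E(F)$. Then $E$ has either good or split multiplicative reduction at each finite place $v$ of $F$, and the bad fibers of its minimal regular model are polygons with at least twelve sides. The $m$-th fiber power of this model is log regular, with the log structure given by the bad fibers. A projective subdivision of its fan gives a regular model $\Xc$ of $E^m$, and changes nothing outside the bad fibers (see section 10 of \cite{Kato94}). Before the subdivision, the strata of a bad fiber are products of points and copies of $\mathbb{G}_m$. Each stratum of $\Xc_v$ is a torsor under a split torus over one of them, and is therefore itself a split torus over the residue field $\kappa_v$.

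For each $v$, fix a prime $\ell$ that is invertible in $\kappa_v$.

\begin{lemma}
\label{lemma:injective}
For every $v$, the cycle class map from $\CH^k(\Xc_v)$ to the $\ell$-adic Borel-Moore homology of $\Xc_v \otimes \overline{\kappa}_v$ is injective.
\end{lemma}

\begin{proof}
If the reduction is good, then $\Xc_v$ is a power of an elliptic curve over a finite field. It satisfies the Tate conjecture by \cite{Spiess99}. For a variety of abelian type over a finite field that satisfies the Tate conjecture, rational and numerical equivalence agree with rational coefficients \cite{Kahn03}. This gives the claim.

If the reduction is bad, we argue as in section 14 of \cite{Jannsen90}. For a variety $Z$ over $\kappa_v$, consider the cycle class maps from $\CH_a(Z, b) \otimes \Qb_\ell$ to the generalized eigenspace of Frobenius with eigenvalue $1$ in $H^{\mathrm{BM}}_{2a + b}(Z \otimes \overline{\kappa}_v, \Qb_\ell(-a))$. They are compatible with the localization sequences. When $Z$ is an affine space, they are bijective for all $a$ and $b$, because the higher $K$-groups of a finite field are torsion. By the five lemma, they are then bijective for split tori, and for varieties stratified by split tori.
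\end{proof}

Let $R$ be the strict henselization of $\Oc_F$ at $v$, with fraction field $L$, and let $I$ be the absolute Galois group of $L$. Put $V_\ell := \Sym^m H^1(E_{\Qbar}, \Qb_\ell)(k)$. The Hochschild-Serre spectral sequence gives
\begin{equation}
\label{eq:HS}
e\, H^{m+1}(E^m_L, \Qb_\ell(k+1)) = H^1(I, V_\ell(1)) = (V_\ell)_I,
\end{equation}
where the last term is the space of coinvariants. For $\xi \in \HM(E)$, denote by $\rho_v(\xi) \in (V_\ell)_I$ its $\ell$-adic regulator over $L$. If $E$ has good reduction at $v$, then $(V_\ell)_I = V_\ell$.

\begin{prop}
\label{prop:criterion}
Suppose that $E[12] \subset E(F)$. A class $\xi \in \HM(E)$ is integral if and only if $\rho_v(\xi) = 0$ for every place $v$ of good reduction.
\end{prop}

\begin{proof}
By the localization sequence for $\Xc$, graded by the Adams operations \cite{Soule85}, the class $\xi$ is integral if and only if its boundary $\partial_v \xi \in \CH^k(\Xc_v)$ vanishes for all $v$. Chern classes with supports are compatible with localization \cite{Gillet81}. So the cycle class of $\partial_v \xi$ is, up to sign, the image of $\rho_v(\xi)$ under the boundary map
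\begin{equation}
\label{eq:boundary}
H^{m+1}(E^m_L, \Qb_\ell(k+1)) \to H^{m+2}_{\Xc_v \otimes \overline{\kappa}_v}(\Xc_R, \Qb_\ell(k+1)).
\end{equation}
As $\Xc$ is regular, absolute purity \cite{Fujiwara02} identifies the target with the group $H^{\mathrm{BM}}_{m}(\Xc_v \otimes \overline{\kappa}_v, \Qb_\ell(-k))$. By Lemma \ref{lemma:injective}, the vanishing of $\rho_v(\xi)$ thus implies that of $\partial_v \xi$. At a place of good reduction the converse holds as well, since there the restriction of \eqref{eq:boundary} to the image of $e$ is the isomorphism \eqref{eq:HS} onto $V_\ell$.

It remains to see that $\rho_v(\xi)$ always vanishes at a place of split multiplicative reduction. By Tate's uniformization, we have $(V_\ell)_I \cong \Qb_\ell(-k)$ as a module for $\Gal(\overline{\kappa}_v/\kappa_v)$. Since $\xi$ is defined over $F$, the element $\rho_v(\xi)$ is fixed by Frobenius. As $k \ge 1$, it is zero.
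\end{proof}

\subsection{Places of Good Reduction}
We enlarge $F$ further, so that it contains $\sqrt{d(t)}$ for all $t \in S$, and all the points of $Y(12)$ above $S$ are rational over $F$. Let $v$ be a place of good reduction of $E$, and choose $N \in \{3, 4\}$ invertible in $\kappa_v$. A basis of $E[N]$ gives a section $x \in Y(N)(R)$, whose closed point we denote by $\bar x$. Singular moduli are algebraic integers, and $Y(N)$ is finite over the $j$-line. So each point $y$ above $S$ also extends to a section in $Y(N)(R)$. Let $(x \cdot y)_v \ge 0$ be the intersection multiplicity of the two sections. If it is positive, then $y$ passes through $\bar x$, and specialization identifies $\Vc_y$ with $\Vc_{\bar x} = V_\ell$.

\begin{prop}
\label{prop:residue}
Up to a universal sign, we have
\begin{equation}
\label{eq:residue}
\rho_v(\xi_D(E)) = \sum_{y} c(j(y))\, (x \cdot y)_v\, \lambda_y,
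\end{equation}
where $y$ runs over the sections above $S$ that pass through $\bar x$.
\end{prop}

\begin{proof}
By the Leray spectral sequence, the $\ell$-adic regulator of $\Xi_D$ is a class $\theta \in H^1(U_L, \Vc(1))$, and $\rho_v(\xi_D(E))$ is its pullback along $x$. By \eqref{eq:Xi}, the residue of $\theta$ at a point $y$ above $S$ is $c(j(y)) \lambda_y$, up to a universal sign.

The class $\theta$ also has a residue along the special fiber of the smooth curve $Y(N)_R$. This is a section of $\Vc$ over a dense open subset of $Y(N) \otimes \overline{\kappa}_v$. By Igusa's theorem (see chapter 10 of \cite{KM85}), the $\ell$-adic monodromy group of the universal curve over each component is open in $\SL_2(\Zb_\ell)$. It has no invariants in $\Sym^m$, so this residue is zero.

Let $B$ be the strict henselization of $Y(N)_R$ at $\bar x$. Let $\pi$ be a uniformizer of $R$, and let $f_y \in B$ be an equation for the section $y$, for each $y$ in \eqref{eq:residue}. The scheme
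$$
T := \mathrm{Spec}\, B\big[ \pi^{-1}, \textstyle\prod_y f_y^{-1} \big]
$$
maps to $U_L$, and $\Vc$ is constant on it with fiber $V_\ell$. The ring $B$ is factorial, and its units are $\ell$-divisible. By Kummer theory, the classes $(\pi)$ and $(f_y)$ therefore form a basis of $H^1(T, \Qb_\ell(1))$. The coefficients of $\theta$ in this basis are its residues, so
$$
\theta|_T = \pm \sum_y (f_y) \otimes c(j(y)) \lambda_y.
$$
The point $x \in U(L)$ factors through $T$. The isomorphism $H^1(I, \Qb_\ell(1)) = \Qb_\ell$ sends the Kummer class of $f_y(x)$ to its valuation, which is $(x \cdot y)_v$. This proves \eqref{eq:residue}.
\end{proof}

For the next statement, $F$ is again any field of definition of $D$ and $E$.

\begin{cor}
\label{cor:integral}
If $1/(j(E) - t)$ is an algebraic integer for every $t \in S$, then $\xi_D(E)$ is integral.
\end{cor}

\begin{proof}
Enlarge $F$ as above, and let $v$ be a place of good reduction. A section above $t$ that passes through $\bar x$ would give $v(j(E) - t) > 0$, contrary to the hypothesis. So the sum in \eqref{eq:residue} is empty, and Prop.\ \ref{prop:criterion} applies.
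\end{proof}

\begin{rmk}
Some hypothesis on $j(E)$ is needed for these classes to be integral. Suppose that $k$ is even, $D = D_d$, and $v(H_d(j(E))) > 0$ at a place $v$ of good ordinary reduction. The reduction of $E$ then has exactly two endomorphisms with square $d$. So the sum in \eqref{eq:residue} is non-empty, all the $\lambda_y$ in it are equal, and $\xi_D(E)$ is not integral.
\end{rmk}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:two} and \ref{thm:rank}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $k$ is even, the divisor $D_d$ is defined over $\Qb$. It is principal by Prop.\ \ref{prop:principal}, and we take $\xi := \xi_{D_d}(E)$.

Let $v$ be a finite place of $\Qbar$, and $t$ a root of $H_d$. If $v(j(E)) < 0$, then $v(j(E) - t) < 0$. If $v(j(E)) \ge 0$, then all the factors of $H_d(j(E)) = \prod_t (j(E) - t)$ have non-negative valuation, while the product has non-positive valuation. So $v(j(E) - t) = 0$. This shows that $1/(j(E) - t)$ is an algebraic integer, and $\xi$ is integral by Corollary \ref{cor:integral}. If $E$ had CM, then $j(E) - t$ would be a unit. This is impossible, as no difference of singular moduli is a unit by Corollary 1.3 in \cite{Li21}.

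For $D = D_d$, all the coefficients in \eqref{eq:GD} are equal to $|d|^{k/2}/u$, where $u = u(t)$ only depends on $d$. Also $\sigma$ permutes the roots of $H_d$. Prop.\ \ref{prop:arch} now gives the equality in \eqref{eq:main} with $C = C_k |d|^{k/2}/u$, and the sum is non-zero by \eqref{eq:negative}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:Q} and \ref{cor:powers}]
We have $H_d(j(E)) = 1/n$, where $d$ is the discriminant of $j_0$. Since $\HD(E)$ is one-dimensional, Corollary \ref{cor:Q} follows from Theorem \ref{thm:main}.

The cohomology $H^{2q}(X)$ is a direct sum of copies of $\Sym^{2k} H^1(E)(k - q)$, with $0 \le k \le q$ and $2k \le g$. By the invariant theory of $\SL_2$, the inclusions of the summands can be built from projections, permutations and divisor classes, so they are induced by correspondences defined over $\Qb$. The real Deligne cohomology decomposes accordingly. The summands with $k$ odd contribute nothing to it, and those with $k = 0$ are spanned by algebraic cycles. As $g \le 15$, the remaining ones have $2k \in \{4, 8, 12\}$. These are covered by Corollary \ref{cor:Q}, because correspondences preserve integrality and commute with the regulator.
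\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Take $m = 4$ and $D = D_{-3} = [0]$. By Prop.\ \ref{prop:arch} and \eqref{eq:negative}, the class $\xi_D(E)$ has non-zero regulator. To prove that it is integral, we enlarge the field and show that \eqref{eq:residue} vanishes at every place $v$ of good reduction. The sum is empty unless $v(j(E)) > 0$. In that case $v$ lies above $2$, and we normalize it by $v(2) = 1$, so that $0 < v(j(E)) \le 12$.

We use $N = 3$. The component of $Y(3)_R$ that contains $x$ is the base $\mathrm{Spec}\, R[\mu, (\mu^3 - 1)^{-1}]$ of the Hesse pencil, on which
$$
j = \frac{27 \mu^3 (\mu^3 + 8)^3}{(\mu^3 - 1)^3}.
$$
It has four sections $y$ above $j = 0$, given by the roots $\mu_y$ of $\mu (\mu^3 + 8)$. They all pass through $\bar x$, and $v(\mu_y - \mu_{y'}) = 1$ for $y \neq y'$. Moreover,
$$
\sum_y v(\mu(x) - \mu_y) = \frac{v(j(E))}{3} \le 4.
$$
If one of the four terms were larger than $1$, the other three would be equal to $1$, which is impossible. If one of them is smaller than $1$, then all four are equal. Otherwise all four are equal to $1$. So $(x \cdot y)_v$ does not depend on $y$, and $\rho_v(\xi_D(E))$ is a multiple of $\sum_y \lambda_y$.

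The stabilizer of $\bar x$ in $\GL_2(\Zb/3\Zb)$ is the automorphism group of the supersingular elliptic curve in characteristic $2$, which is the binary tetrahedral group. It permutes the four sections $y$ together with the classes $\lambda_y$, and hence fixes $\sum_y \lambda_y$. Its action on $V_\ell$, the fourth symmetric power of a faithful two-dimensional representation of determinant one, factors through $A_4$. The character takes the values $5, 1, -1$ on the elements of order $1, 2, 3$. The space of invariants thus has dimension $(5 + 3 - 8)/12 = 0$. Hence $\rho_v(\xi_D(E)) = 0$, and $\xi_D(E)$ is integral by Prop.\ \ref{prop:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank}]
By Prop.\ \ref{prop:principal}, we can choose non-zero principal CM divisors $D^{(1)}, \dots, D^{(n)}$ whose supports are disjoint and Galois stable. Let $F_0$ be a number field over which they are all defined. In case (1), we take $n$ of the thirteen rational singular moduli as the divisors, and $F_0 = \Qb$. Let $P(X) \in \Zb[X]$ be the monic, separable polynomial whose roots form the union of the supports.

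Let $p$ be a prime that is unramified in $F_0$. The reciprocal of the polynomial $p P(X) - 1$ is Eisenstein at the primes above $p$, so $p P(X) - 1$ is irreducible over $F_0$. Let $\alpha$ be a root, $F := F_0(\alpha)$, and $E/F$ an elliptic curve with $j(E) = \alpha$. Since $P(\alpha) = 1/p$, the number $\alpha$ determines $p$ and is not an algebraic integer. In particular $E$ has no CM. As in the proof of Theorem \ref{thm:main}, the number $1/(\alpha - t)$ is an algebraic integer for every root $t$ of $P$. By Corollary \ref{cor:integral}, the classes $\xi_b := \xi_{D^{(b)}}(E)$ are integral for $1 \le b \le n$.

As $p \to \infty$, the complex roots of $P(X) - 1/p$ converge to the distinct roots of $P$. Fix a point $t_a$ in the support of $D^{(a)}$ for each $a$. By irreducibility, there are embeddings $\sigma_a : F \to \Cb$ that are the identity on $F_0$ and satisfy $\sigma_a(\alpha) \to t_a$. By Prop.\ \ref{prop:arch},
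$$
r_{\sigma_a}(\xi_b) = C_k\, G^{\mathrm{id}}_{D^{(b)}}(z_{\sigma_a(\alpha)}).
$$
The function $G^{\mathrm{id}}_{D^{(b)}}$ does not depend on $p$. It has a logarithmic singularity at $z_{t_b}$, and is continuous at $z_{t_a}$ for $a \neq b$. So the diagonal entries of the matrix $(r_{\sigma_a}(\xi_b))$ tend to infinity in absolute value, and the other entries stay bounded. For all large $p$ the matrix is invertible, and \eqref{eq:reg} has rank at least $n$. This proves (2).

In case (1), the polynomial $P$ has $n$ distinct real roots, and so does $P(X) - 1/p$ for large $p$. Then $F$ is totally real of degree $n$, and $\HD(E) = \Rb^n$ because $k$ is even. The regulator is therefore surjective.
\end{proof}

\end{document}
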